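# A finitely presented branch group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented branch group. It is just-infinite, self-similar and contracting. The same method gives a nontrivial finitely presented group isomorphic to its direct square. By a separate construction, we embed every finitely generated residually finite group in a branch group with property (T).

## 1. Introduction

A group acting faithfully on a spherically homogeneous rooted tree is a *branch group* if it is transitive on each level and each rigid level stabilizer has finite index. Just-infinite branch groups form one of the three classes in the classification of just-infinite groups [G00].

Kionke and Schesler [KS] embedded every finitely generated residually finite group in a finitely generated branch group. This answered a question of Bartholdi, Grigorchuk and Šunić about non-amenable branch groups. Two more basic existence questions (see [BGS, G05]) have, to my knowledge, remained open. Is there a finitely presented branch group? Is there a branch group with property (T)? We answer both.

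**Theorem A.** *There are a finitely presented perfect group $G$, a nontrivial finite transitive permutation group $(A,X)$, and an isomorphism $G\cong G\wr_X A$ whose associated action on the tree $X^*$ is faithful and contracting. In particular, $G$ is a finitely presented just-infinite branch group.*

Finitely generated groups with $G\cong G\wr A$ go back to P. Neumann [Neu]. The classical branch groups have only infinite presentations [BGS, BGH]. All previously known finitely presented faithful contracting groups were virtually nilpotent [Nek]. An infinite finitely presented residually finite torsion group was recently obtained from a Steinberg group [OAI]; our construction is independent of that work.

The method also answers Problem FP2 of [BMS], usually attributed to Hirshon.

**Theorem B.** *There is a nontrivial finitely presented group $\Gamma$ with $\Gamma\cong\Gamma\times\Gamma$. It can be chosen to have property (T).*

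Finitely generated examples are due to Tyrer Jones [TJ] and Meier [Me]. Baumslag and Miller [BM] found a nontrivial finitely presented group that surjects onto its square. The recent preprint [PT] gives a finitely generated example with property (T), using a finitely generated ring isomorphic to its square. We construct a finitely presented such ring.

**Theorem C.** *Every finitely generated residually finite group embeds in a just-infinite branch group with property (T). There is also a self-similar branch group with property (T) generated by a finite automaton.*

Previously known fixed point properties of branch groups include FA [DG] and FW [MNZ], both weaker than (T). I do not know whether a branch group can be finitely presented and have (T) at the same time.

**The idea of Theorem A.** Let $\Phi$ be finitely presented and let $\psi\colon\Phi\to\Phi\wr A$ be surjective. Finitely many relations kill $\ker\psi$. But they must then be imposed again in the sections, and in the sections of sections, which normally produces an infinite presentation.

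We sort the relations into three types. For each type we add generators, called *carriers*, that satisfy a relation of this type. Their sections run through all defining relations of the type, including their own. The carrier relation then forces all these relations one level down. Each new generator needs a new relation to determine its sections, but these new relations all have the same type, so the process closes up. This self-reference is in the spirit of Kleene's recursion theorem and of fixed-point tilings [DRS].

**A conflicting statement in the literature.** Theorem A contradicts the assertion in [Bar] that finitely generated contracting semi-fractal regular branch groups are never finitely presented. That argument minimizes the length of the longest relator and uses an inequality $|w_i|\le(|w|+1)/2$ for sections. Contraction gives this inequality for lengths in the group, but not for words in the free group. Shortening a section uses some short relations, which cannot then be discarded. So, as I understand it, the argument does not exclude a group presented by its short relations.

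## 2. Preliminaries

Actions are on the left, and $[g,h]=ghg^{-1}h^{-1}$. If $A$ acts on a finite set $X$, put $H\wr A=H^X\rtimes A$. Write $h@x$ for the element of $H^X$ with entry $h$ at $x$ and $1$ elsewhere, so that $a(h@x)a^{-1}=h@ax$.

A homomorphism $G\to G\wr A$, written $g\mapsto a\prod_x g|_x@x$, defines an action on $X^*$ by $g(xw)=a(x)\,g|_x(w)$. The *sections* satisfy $(gh)|_x=g|_{h(x)}h|_x$. The action is *contracting* if some finite subset of $G$ contains all sufficiently deep iterated sections of each element.

**Lemma 2.1.** *For $k\ge0$, let $G_k$ be a perfect group of automorphisms of the tree with finite alphabets $X_k,X_{k+1},\dots$, each of size at least $2$. Suppose $G_k=G_{k+1}\wr A_k$ with $A_k$ transitive on $X_k$. Then $G_0$ is a just-infinite branch group.*

*Proof.* The action is level-transitive. The $k$th level stabilizer equals the $k$th rigid level stabilizer and is a direct power of $G_k$, so it is perfect. Every nontrivial normal subgroup of a branch group contains the derived subgroup of some rigid level stabilizer [G00, proof of Theorem 4]. ∎

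A group is *superperfect* if its first and second integral homology vanish. This class is closed under extensions, by the Lyndon–Hochschild–Serre spectral sequence. It contains the simple groups $\mathrm{GL}_m(\mathbb F_2)$ for $m\ge5$ [St]. Put
$$Q=\mathrm{GL}_5(\mathbb F_2).$$

A *type* is a finite superperfect group $P$ together with homomorphisms $m_1,\dots,m_n\colon Q\to P$ whose images generate $P$. Homomorphisms $h_1,\dots,h_n\colon Q\to H$ *satisfy the relation* $P(h_1,\dots,h_n)$ if there is a homomorphism $\varphi\colon P\to H$ with $\varphi m_i=h_i$ for all $i$.

Equivalently, $w(h_1,\dots,h_n)=1$ for every $w$ in the kernel of the map from the free product $Q^{*n}$ onto $P$. We call these $w$ the *relators* of the type. Finitely many of them imply the rest.

**Lemma 2.2.** *If $w(h_1,\dots,h_n)$ is central in $H$ for every relator $w$ of $P$, then $P(h_1,\dots,h_n)$ holds.*

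*Proof.* We have a homomorphism $P\to H/Z(H)$. It lifts to $\varphi\colon P\to H$, since $H^2(P,Z(H))=0$. The maps $\varphi m_i$ and $h_i$ differ by a homomorphism $Q\to Z(H)$, which is trivial. ∎

The next lemma is a standard commutator trick; compare [Se, KS].

**Lemma 2.3.** *Let $f=(f_y)_{y\in X}\colon Q\to H^X$ be a homomorphism and let $x$ be a point of its support. Suppose $a',a''\in A$ fix the rest of the support and send $x$ to two distinct points outside it. Then $f_x(Q)@x$ lies in the group generated by $f(Q)$ and its conjugates by $a'$ and $a''$.*

*Proof.* We have $[f(q),a']=(f_x(q)@x)(f_x(q)^{-1}@a'x)$, and similarly for $a''$. Hence $[[f(q),a'],[f(q'),a'']]=f_x([q,q'])@x$. Finally, $Q$ is perfect. ∎

**Lemma 2.4.**

1. *For $m\ge5$, the group $\mathrm{GL}_m(\mathbb F_2)$ is generated by six copies of $Q$, repetitions allowed.*
2. *The same holds for a finite product of such groups with pairwise distinct $m$.*
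3. *Let $S\subset\mathbb F_2^n$ be linearly independent, with $n-|S|\ge\max(5,|S|)$. Its pointwise stabilizer $\operatorname{Fix}(S)\le\mathrm{GL}_n(\mathbb F_2)$ is generated by twelve copies of $Q$.*

*Proof.* (1) First let $m=5k$. Use $5\times5$ matrices over $M_k(\mathbb F_2)$, with $Q$ the subgroup having scalar entries. Choose generators $g_1,g_2$ of $\mathrm{GL}_k(\mathbb F_2)$; they generate the ring $M_k(\mathbb F_2)$.

Consider the group generated by $Q$ and its conjugates by $\operatorname{diag}(g_i,1,1,1,1)$ for $i=1,2$. The set of $r$ for which it contains all block elementary matrices $e_{ab}(r)$ is a ring containing $1,g_1,g_2$. So these three copies of $Q$ generate $\mathrm{GL}_{5k}(\mathbb F_2)$. If $5k\le m<5k+5$, two overlapping coordinate copies of $\mathrm{GL}_{5k}(\mathbb F_2)$ generate $\mathrm{GL}_m(\mathbb F_2)$.

(2) Take diagonal copies of $Q$. A subdirect product of pairwise non-isomorphic finite simple groups is the full product.

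(3) Write $\mathbb F_2^n=\langle S\rangle\oplus F'$, so that $\operatorname{Fix}(S)=\operatorname{Hom}(F',\langle S\rangle)\rtimes\mathrm{GL}(F')$. Choose a surjection $h\colon F'\to\langle S\rangle$. The group generated by $\mathrm{GL}(F')$ and its conjugate by $h$ meets $\operatorname{Hom}(F',\langle S\rangle)$ in a right $\operatorname{End}(F')$-submodule. This submodule contains $h\circ(1-g)$ for all $g\in\mathrm{GL}(F')$. The elements $1-g$ generate $\operatorname{End}(F')$ as a right ideal, so the submodule is everything. Now apply (1). ∎

## 3. The construction

The construction refers to itself, so we fix its ingredients in a strict order.

### 3.1. Symbols and formal relations

Put $(n_1,n_2,n_3)=(2,3,7)$. Let $V$ consist of the following 49 symbols.

- Thirteen *deep* symbols: $t$, and the twelve *carriers* $c_{k,i}$ with $1\le k\le3$ and $1\le i\le n_k$.
- Thirty-six *rooted* symbols: $\alpha_1,\dots,\alpha_6$; $\gamma_1,\dots,\gamma_6$; $u_1,\dots,u_{12}$; and $r_c$ for each carrier $c$.

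Let $J$ be the following set of 28 formal expressions. The types $P_1,P_2,P_3$ will be defined in §3.4.

- **(R1)** $P_1(t,u_i)$, for $1\le i\le12$.
- **(R2)** $P_2(t,c,r_c)$, for each carrier $c$.
- **(R3)** $P_3(t,\gamma_1,\dots,\gamma_6)$.
- **(R4)** $P_k(c_{k,1},\dots,c_{k,n_k})$, for $k=1,2,3$.

Let $J_k\subset J$ consist of the expressions involving $P_k$, including the one in (R4). Write $j\in J_k$ as $P_k(v_{j,1},\dots,v_{j,n_k})$.

### 3.2. The finite permutation group

Take a large finite set $\Omega$ containing distinct points
$$s_{v,j}\quad(v\in V,\ j\in J),\qquad x_j\quad(j\in J).$$
Put $S=\{s_{v,j}\}$. Choose fourteen disjoint *blocks* $\Omega_b\subset\Omega$, indexed by the deep symbols and one further index $*$, such that:

- $s_{v,j}\in\Omega_v$ if $v$ is deep, and $s_{v,j}\in\Omega_*$ if $v$ is rooted;
- each block has at least three points outside $S$;
- the blocks have pairwise distinct sizes.

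We also require $|\Omega|\ge2|S|+28|Q|$.

Let $F$ be the $\mathbb F_2$-vector space with basis $\Omega$, and put
$$A=\mathrm{GL}(F),\qquad X=F\setminus\{0\}.$$
The action of $A$ on $X$ is 2-transitive, and $\operatorname{Sym}(\Omega)\le A$. Put
$$Y_b=\langle\Omega_b\rangle\setminus\{0\},\qquad C=\prod_b\mathrm{GL}(\langle\Omega_b\rangle)\le A,$$
where $C$ fixes the basis vectors outside the blocks.

We now interpret each rooted symbol as an embedding $Q\to A$. By Lemma 2.4, we can choose the $\alpha_i$ so that their images generate $A$, the $\gamma_i$ so that their images generate $C$, and the $u_i$ so that their images generate $\operatorname{Fix}(S)$.

Fix $q_0\in Q\setminus\{1\}$. For a carrier $c=c_{k,i}$, define $r_c$ as follows. For $j\in J_k$ put $s_j=s_{v_{j,i},j}$. Choose pairwise disjoint sets $O_j\subset\Omega$ of size $|Q|$ with $O_j\cap S=\{s_j\}$ and $x_j\in O_j$. Let $r_c\colon Q\to\operatorname{Sym}(\Omega)$ be an action that is regular on each $O_j$, is trivial elsewhere, and satisfies $r_c(q_0)s_j=x_j$.

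### 3.3. The recursion

Let $K_*=A$, and let $K_v$ be a copy of $Q$ for each deep symbol $v$. Let $\Phi$ be the free product of the fourteen finite groups $K_b$. Every symbol $v\in V$ now denotes an embedding $Q\to\Phi$.

Define $\psi\colon\Phi\to\Phi\wr A$ by sending $A$ identically to the top group and setting
$$\psi(t(q))=\prod_{v\in V,\ j\in J}v(q)@s_{v,j},\qquad
\psi(c_{k,i}(q))=\prod_{j\in J_k}v_{j,i}(q)@x_j.\tag{1}$$

### 3.4. The three types

**Type 1.** Let $P_1=Q\times Q$, with the two factor inclusions.

**Type 2.** Let $P_2=Q^{Q\sqcup\{\infty\}}\rtimes Q$, where $Q$ acts on itself by left multiplication and fixes $\infty$. Put
$$m_1(q)=(q@1)(q@\infty),\qquad m_2(q)=q@q_0,$$
and let $m_3$ be the inclusion of the top group. By Lemma 2.3, *the images of $m_1$ and $m_3$ already generate $P_2$.*

**Type 3.** Let
$$P_3=\Big(\prod_bK_b^{Y_b}\Big)\rtimes C\ \le\ \Phi\wr A,$$
with the seven homomorphisms $\psi t,\psi\gamma_1,\dots,\psi\gamma_6$. Their images generate $P_3$. Indeed, Lemma 2.3, applied with two transpositions inside a block, yields each $v(Q)@s_{v,j}$. The group $C$ is transitive on each $Y_b$, and the images of the rooted symbols generate $K_*$.

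All three groups are finite and superperfect, being iterated extensions of groups $\mathrm{GL}_m(\mathbb F_2)$ with $m\ge5$.

**Definition.** Let $G$ be the quotient of $\Phi$ by the relations (R1)–(R4), and let $\pi\colon\Phi\to G$ be the quotient map.

The group $G$ is finitely presented. It is perfect because it is generated by perfect groups. For $j\in J_k$, let $\varphi_j\colon P_k\to G$ be the homomorphism with $\varphi_jm_i=\pi v_{j,i}$.

## 4. The isomorphism $G\cong G\wr A$

**Lemma 4.1.** *Let $j\in J_k$ be one of (R1)–(R3). There is an injective homomorphism $\iota_j\colon P_k\to\Phi\wr A$ with $\iota_jm_i=\psi v_{j,i}$. Every coordinate of every element of its image lies in one of the groups $K_b$.*

*Proof.* For (R1), put $\iota_j(q,q')=\psi(t(q))\,u_i(q')$. The two factors commute, because the first is supported on $S$ and the second fixes $S$ pointwise. For (R3), take the inclusion.

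For (R2), let $c=c_{l,i}$, and use the points $s_h$, $h\in J_l$, from the definition of $r_c$. Map the top group by $r_c$. For $y\in Q$, send
$$q@y\longmapsto\prod_{h\in J_l}v_{h,i}(q)@\,r_c(y)s_h.$$
Send $q@\infty$ to $\psi(t(q))$ with its coordinates at the points $s_h$ deleted. These copies of $Q$ have disjoint nonempty supports, and $r_c(Q)$ permutes them as required. So we obtain an injective homomorphism. It sends $m_1,m_2,m_3$ to $\psi t,\psi c,\psi r_c$. ∎

**Lemma 4.2.** *The map $\psi$ induces a surjection $\bar\psi\colon G\to G\wr A$.*

*Proof.* The composite $\Phi\to\Phi\wr A\to G\wr A$ respects (R1)–(R3) by Lemma 4.1. It respects (R4) because the homomorphism
$$P_k\to G\wr A,\qquad p\mapsto\prod_{j\in J_k}\varphi_j(p)@x_j\tag{2}$$
sends $m_i(q)$ to the image of $c_{k,i}(q)$. Finally, $\psi(\Phi)$ contains $A$ and $P_3$, which together generate $\Phi\wr A$. ∎

**Proposition 4.3.** *The map $\bar\psi$ is an isomorphism.*

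*Proof.* We construct a left inverse. Let $\varphi\colon P_3\to G$ be the homomorphism given by (R3). It agrees with $\pi$ on $C$, and $\varphi\psi t=\pi t$.

**Step 1. For $x\in Y_b$, the group $\varphi(K_b@x)$ commutes with $\pi(\operatorname{Stab}_A(x))$.**

The group $C$ is transitive on $Y_b$, and $K_b$ is generated by the groups $v(Q)$ with $s_{v,j}\in\Omega_b$. So it suffices to treat $\varphi(v(Q)@x)$ for $x=s_{v,j}\in\Omega_b$. Let $Z\le A$ consist of the elements whose images centralize this group. Computing in $P_3$ gives $\operatorname{Stab}_C(x)\le Z$.

Choose distinct $x',x''\in\Omega_b\setminus S$, and put $S^+=S\cup\{x',x''\}$. By Lemma 2.3, $\varphi(v(Q)@x)$ lies in the group generated by $\pi t(Q)$ and its conjugates by the images of the transpositions $(x\,x')$ and $(x\,x'')$. By (R1), these three groups commute with the images of $\operatorname{Fix}(S)$, $\operatorname{Fix}((x\,x')S)$ and $\operatorname{Fix}((x\,x'')S)$ respectively. Hence $\operatorname{Fix}(S^+)\le Z$.

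For distinct $y,z\in\Omega$, let $\tau_{y,z}$ send $y$ to $y+z$ and fix the other basis vectors. The $\tau_{y,z}$ with $y\ne x$ generate $\operatorname{Stab}_A(x)$. If $y\notin S^+$, then $\tau_{y,z}\in\operatorname{Fix}(S^+)$. If $y\in S^+\setminus\{x\}$, choose $y'\notin S^+$ in the same block as $y$. The transposition $(y\,y')$ lies in $\operatorname{Stab}_C(x)$ and conjugates $\tau_{y,z}$ into $\operatorname{Fix}(S^+)$. In both cases $\tau_{y,z}\in Z$.

**Step 2. There is a homomorphism $\Theta\colon\Phi\wr A\to G$ extending $\varphi$ and equal to $\pi$ on the top group.**

For $g\in K_b$ and $x\in X$, choose $y\in Y_b$ and $a\in A$ with $ay=x$. Put
$$\sigma_x(g)=\pi(a)\,\varphi(g@y)\,\pi(a)^{-1}.$$
This is independent of $a$ by Step 1, and independent of $y$ because $C$ is transitive on $Y_b$. Since $\Phi$ is the free product of the $K_b$, we obtain homomorphisms $\sigma_x\colon\Phi\to G$ with
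$$\pi(a)\sigma_x(g)\pi(a)^{-1}=\sigma_{ax}(g).\tag{3}$$

Given $b,b'$, possibly equal, choose distinct $y\in Y_b$ and $y'\in Y_{b'}$. The groups $K_b@y$ and $K_{b'}@y'$ commute in $P_3$. By (3) and 2-transitivity, $\sigma_x(K_b)$ and $\sigma_{x'}(K_{b'})$ commute whenever $x\ne x'$. Thus $\Theta(g@x)=\sigma_x(g)$ and $\Theta(a)=\pi(a)$ define the required homomorphism.

**Step 3. We have $\Theta\psi=\pi$.**

This holds on $A$, and it holds on $t(Q)$ because $\Theta$ extends $\varphi$. Let $c$ be a carrier and let $j$ be the relation $P_2(t,c,r_c)$. The homomorphisms $\Theta\iota_j$ and $\varphi_j$ agree on the images of $m_1$ and $m_3$, which generate $P_2$. Hence they agree on the image of $m_2$. That is, $\Theta\psi c=\pi c$.

**Step 4. Each $\sigma_x$ factors through $G$.**

Let $w$ be a relator of $P_k$. By (R4), Step 3 and (1),
$$1=\pi\big(w(c_{k,1},\dots,c_{k,n_k})\big)=\prod_{j\in J_k}\sigma_{x_j}\big(w(v_{j,1},\dots,v_{j,n_k})\big).$$
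The factors lie in the pairwise commuting groups $\sigma_{x_j}(\Phi)$. So the $j$th factor is central in $\sigma_{x_j}(\Phi)$. This holds for every $w$, and Lemma 2.2 shows that all these factors are trivial.

Thus $\sigma_{x_j}$ kills the relators of relation $j$. By (3), all the $\sigma_x$ have the same kernel. Hence each of them kills every defining relator of $G$.

It follows that $\Theta$ induces a homomorphism $G\wr A\to G$. By Step 3, this is a left inverse of the surjection $\bar\psi$. ∎

## 5. Contraction and faithfulness

We now take sections in $G$ with respect to $\bar\psi$. Let $B\le G$ be generated by the groups $\pi v(Q)$ with $v$ deep. By (1), $\bar\psi$ embeds $B$ in $\prod_{x\in X}B_x$, where
$$B_x=\begin{cases}\pi v(Q)&\text{if }x=s_{v,j},\\ \varphi_j(P_k)&\text{if }x=x_j,\ j\in J_k,\\ 1&\text{otherwise.}\end{cases}$$
In particular, $B$ is finite.

Write $g\in G$ as a product of elements of $\pi(A)$ and elements $\pi v(q)$ with $v$ deep. Let $\ell(g)$ be the least possible number of factors of the second kind.

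**Lemma 5.1.** *For $g\in G$ and $x\in X$, either $\ell(g|_x)<\ell(g)$ or $g|_x\in B$.*

*Proof.* Elements of $\pi(A)$ have trivial sections. By (1), $g|_x$ is therefore a product of at most $\ell(g)$ elements $\pi v(q)$ with $v\in V$. If one of these symbols is rooted, then $\ell(g|_x)<\ell(g)$. Otherwise $g|_x\in B$. ∎

Put $D=\max_{g\in B}\ell(g)$. Then $\ell(g|_x)\le\max(\ell(g)-1,D)$. So all sufficiently deep sections of any element lie in the finite set $\{g:\ell(g)\le D\}$, and the action is contracting.

Let $N$ be the kernel of the action on $X^*$. Elements of $N$ have trivial top component, and their sections lie in $N$. Since $\bar\psi$ is injective, every nontrivial element of $N$ has a nontrivial section in $N$.

**Lemma 5.2.** *We have $N\cap B_x=1$ for every $x\in X$.*

*Proof.* We first show that each $K_b$ maps injectively to $G/N$. The group $A$ acts faithfully on the first level. For deep $v$, it suffices to show $\pi v(Q)\not\le N$, since $Q$ is simple. This follows as soon as it is known for some symbol occurring as a coordinate of $\psi v$. Now $\psi t$ has rooted coordinates. For every carrier $c\ne c_{2,2}$, the map $\psi c$ has $t$ or a rooted symbol as a coordinate. Finally, $\psi c_{2,2}$ has $c_{1,1}$ as a coordinate.

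It remains to show that $\varphi_j(p)\in N$ implies $p=1$. Suppose first that $j$ is one of (R1)–(R3). Then $\bar\psi\varphi_j(p)$ is the image of $\iota_j(p)$. So $\iota_j(p)$ has trivial top component, and its coordinates map into $N$. These coordinates lie in the groups $K_b$, so they are trivial. Since $\iota_j$ is injective, $p=1$.

If $j\in J_k$ is in (R4), choose $j'\in J_k$ among (R1)–(R3). By (2), $\varphi_{j'}(p)$ is a section of $\varphi_j(p)$. It therefore lies in $N$, and again $p=1$. ∎

**Proof of Theorem A.** Suppose $N\ne1$, and choose $g\in N\setminus\{1\}$ with $\ell(g)$ minimal. It has a nontrivial section $g'\in N$. By minimality and Lemma 5.1, $g'\in B$. In turn, $g'$ has a nontrivial section, which lies in some $N\cap B_x$. This contradicts Lemma 5.2.

So the action is faithful. Proposition 4.3 and Lemma 2.1 complete the proof. ∎

**Corollary 5.3.** *There is an infinite, finitely presented, residually finite group $H$ with a finite-index subgroup isomorphic to $H\times H$.*

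*Proof.* Put $d=|X|$ and $H=G^{d-1}=G\times G^{d-2}$. It contains $G^d\times G^{d-2}\cong H\times H$ with index $|A|$. ∎

## 6. A finitely presented group isomorphic to its square

Here we use the same self-reference in algebras, where it is simpler. All algebras are unital and associative over $\mathbb F_2$. The notation is independent of §§3–5.

**Proposition 6.1.** *There is a nonzero finitely presented algebra $R$ with $R\cong M_8(R)\times M_8(R)$.*

*Proof.* Let $\mathcal F$ be the free algebra on $z_0,z_1,z_2,z_3$. Index matrices by $0,\dots,7$. Let $E_{ab}$ be the matrix units and let $U=\sum_aE_{a+1,a}$, with indices modulo $8$. In $\mathcal F$ put $\varepsilon_{ab}=z_1^az_2z_1^{8-b}$. Define an endomorphism $\eta$ of $\mathcal F$ by
$$\eta(z_i)=\varepsilon_{0,i}\,z_3\,\varepsilon_{i,0}+\sum_{a=1}^7\varepsilon_{a,4+i}\,z_3\,\varepsilon_{4+i,a}.$$
Next define $\rho\colon\mathcal F\to M_8(\mathcal F)$ by
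$$\rho(z_0)=1,\qquad\rho(z_1)=U,\qquad\rho(z_2)=E_{00},$$
$$\rho(z_3)=\operatorname{diag}(z_0,\dots,z_3,\eta(z_0),\dots,\eta(z_3)).$$
Then $\rho(\varepsilon_{ab})=E_{ab}$. Checking on generators gives
$$\rho\eta(f)=\operatorname{diag}(f,\eta(f),\dots,\eta(f))\qquad(f\in\mathcal F).\tag{4}$$

Define $\Psi\colon\mathcal F\to M_8(\mathcal F)\times M_8(\mathcal F)$ by $\Psi(z_0)=(1,0)$ and $\Psi(z_i)=(\rho(z_i),\rho(z_i))$ for $i=1,2,3$. It is surjective: its image contains the matrix units of both factors, and these extract each $z_i$ from $\Psi(z_3)$. The target is finitely presented, so $I=\ker\Psi$ is a finitely generated two-sided ideal.

Let $I'$ be the ideal generated by $I$ and $\eta(I)$. It is generated by a finite generating set of $I$ together with its image under $\eta$. The polynomials $\eta(z_i)$ do not involve $z_0$, so both components of $\Psi\eta$ are given by (4). Hence $\Psi(I')=M_8(I')\times M_8(I')$. Since $I'\supseteq\ker\Psi$, the finitely presented algebra $R=\mathcal F/I'$ satisfies $R\cong M_8(R)\times M_8(R)$.

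It remains to show $R\ne0$. Let $M$ be the vector space whose basis is the set of eventually zero sequences in $\{0,\dots,7\}^{\mathbb N}$. Splitting off the first letter identifies $M$ with $M^8$, and $\operatorname{End}M$ with $M_8(\operatorname{End}M)$. Define operators by
$$Z_0=1,\quad Z_1=U,\quad Z_2=E_{00},\quad Z_3=\operatorname{diag}(Z_0,\dots,Z_7),$$
$$Z_{4+i}=\operatorname{diag}(Z_i,Z_{4+i},\dots,Z_{4+i})\qquad(0\le i\le3).$$
These recursions are well founded. On the zero sequence, $Z_3$ is determined by $Z_0$, and then $Z_{4+i}$ is determined by $Z_i$. On other sequences, induct on the position of the last nonzero letter.

Let $\chi\colon\mathcal F\to\operatorname{End}M$ send $z_i$ to $Z_i$. The formula for $\eta$ gives $\chi\eta(z_i)=Z_{4+i}$. Hence $\chi=M_8(\chi)\circ\rho$, and so $\chi(I)=0$. For $f\in I$, equation (4) shows that $Y=\chi\eta(f)$ satisfies $Y=\operatorname{diag}(0,Y,\dots,Y)$. Thus $Y$ kills every sequence containing a zero, so $Y=0$. Therefore $\chi(I')=0$ and $R\ne0$. ∎

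**Proof of Theorem B.** The Leavitt algebra
$$L=\mathbb F_2\langle a_0,a_1,b_0,b_1\mid b_ia_j=\delta_{ij},\ a_0b_0+a_1b_1=1\rangle$$
is nonzero, and $z\mapsto(b_iza_j)_{i,j}$ is an isomorphism $L\cong M_2(L)$. Hence $L\cong M_8(L)$. So $R'=R\otimes L$ is a nonzero finitely presented ring with $R'\cong R'\times R'$.

Let $\Gamma=\mathrm{St}_5(R')$ be its Steinberg group. It is nontrivial because it maps onto the elementary group. For $n\ge4$, the group $\mathrm{St}_n$ of a finitely presented unital ring is finitely presented [KM, Theorem 3] and has property (T) [EJ].

Finally, $\mathrm{St}_5(R'\times R')\cong\Gamma\times\Gamma$. Indeed, the maps $x_{ij}(r)\mapsto x_{ij}(r,0)$ and $x_{ij}(r)\mapsto x_{ij}(0,r)$ give an inverse to the natural map, provided their images commute. The only case that is not a Steinberg relation concerns $x_{ij}(r,0)$ and $x_{ji}(0,s)$. It follows by writing $x_{ji}(0,s)=[x_{jk}(0,s),x_{ki}(0,1)]$ with $k\ne i,j$. ∎

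## 7. Branch groups with property (T)

The use of nonlinear transvections to obtain (T) follows Caprace–Kassabov [CK] and Bartholdi–Kassabov [BK]. We choose the operations so that the group acts on a rooted tree and branches. The notation is again independent of the earlier sections.

### 7.1. The groups

Let $\Lambda$ be finitely generated and residually finite. Choose finite-index normal subgroups $N_n$, $n\ge0$, with trivial intersection. Let $D_n$ be the disjoint union of two copies of $\Lambda/N_n$.

Each $\lambda\in\Lambda$ acts on $D_n$ as a commutator in $\operatorname{Sym}(D_n)$, because $(1,\lambda)$ is conjugate to $(\lambda,1)^{-1}$. Write each generator of $\Lambda$ as a commutator in $\prod_n\operatorname{Sym}(D_n)$. The entries of these commutators, together with an element acting as a full cycle on every $D_n$, generate a group $\Pi$. It is finitely generated and transitive on every $D_n$, and $\Lambda\le[\Pi,\Pi]$. Fix a finite symmetric generating set $\Sigma$ of $\Pi$ and points $o_n\in D_n$.

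Put $p=11$, $V_n=\mathbb F_p^{D_n}$ and $M_k=\prod_{n\ge k}V_n$. These are rings under pointwise operations, and $\Pi$ acts on them by permuting coordinates. Let $\delta_n\in V_n$ be the indicator of $o_n$, and let $\mathbf1_n$ be the identity of $V_n$. Define linear operators $T,Z$ on $M_k$ with zero output in $V_k$ and, for $n>k$,
$$(Tx)_n=x(o_{n-1})\,\delta_n,\qquad(Zx)_n=\big(x(o_k)+\dots+x(o_{n-1})\big)\mathbf1_n.$$

Write points of $M_k^4$ as $(x_1,x_2,x_3,x_4)$. If $f$ does not involve $x_i$, let $E_i(f)$ be the permutation that adds $f$ to $x_i$. Let $G_k$ be generated by
$$E_i(\delta_k),\qquad E_i(Lx_j)\quad(L\in\{1,T,Z\}\cup\Sigma),\qquad E_i(x_jx_l),\tag{5}$$
for distinct $i,j,l$.

Put $X_n=V_n^4$. The output of each generator at level $n$ depends only on its input at levels at most $n$. So $G_k$ acts faithfully on the tree with alphabets $X_k,X_{k+1},\dots$.

If $i\ne m$, $f$ is linear in $x_m$, and $g$ involves neither $x_i$ nor $x_m$, then
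$$[E_i(f),E_m(g)]=E_i(f|_{x_m=g}).\tag{6}$$
Every generator $E_i(f)$ in (5) leaves an index $m$ unused, and so equals $[E_i(x_m),E_m(f)]$. Thus $G_k$ is perfect and is normally generated by the elements $E_i(x_m)$.

### 7.2. Branching

**Proposition 7.1.** *The group $A_k$ induced by $G_k$ on $X_k$ is transitive, and $G_k=G_{k+1}\wr A_k$.*

*Proof.* Let $\mathcal L_k$ be the set of linear operators $L$ with $E_i(Lx_j)\in G_k$ for all $i\ne j$. Let $\mathcal C_k$ be the set of $c\in M_k$ with $E_i(c)\in G_k$ for all $i$. By (6):

- $\mathcal L_k$ is a ring containing $\Pi$, $T$ and $Z$;
- $\mathcal C_k$ is an $\mathcal L_k$-module;
- multiplication by any $c\in\mathcal C_k$ belongs to $\mathcal L_k$.

Transitivity of $\Pi$ gives $V_k\subset\mathcal C_k$. So $A_k$ contains all translations and is transitive. The projection $P$ onto $V_k$ lies in $\mathcal L_k$, and the identity $\mathbf1=\mathbf1_k+Z\delta_k$ of $M_k$ lies in $\mathcal C_k$.

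If $E_i(f)$ is a generator and $L\in\mathcal L_k$, then $E_i(Lf)\in G_k$, by (6) with an unused index. Taking $L=P$ shows that $G_k$ contains $A_k$ as a group of rooted automorphisms.

At $y\in X_k$, the sections of $E_i(Tx_j)$ and $E_i(Zx_j)$ are
$$E_i\big(Tx_j+y_j(o_k)\delta_{k+1}\big)\quad\text{and}\quad E_i\big(Zx_j+y_j(o_k)\mathbf1\big).\tag{7}$$
The sections of the other generators are trivial or are generators of $G_{k+1}$. Hence $G_k\le G_{k+1}\wr A_k$.

For the converse, the elements $E_i(T\delta_k)$, $E_i(L(1-P)x_j)$ and $E_i((1-P)(x_jx_l))$, with $L$ as in (5), lie in $G_k$. They generate the diagonal copy of $G_{k+1}$ in $G_{k+1}^{X_k}$.

Let $\mathcal H$ be the set of functions $h\colon X_k\to\mathbb F_p$ such that
$$\prod_{y\in X_k}E_i(h(y)x_j)@y\in G_k\quad\text{for all }i\ne j.$$
This is an $A_k$-invariant unital ring, by (6). The element
$$[E_1(x_4x_3),E_4(ZPx_2)]=E_1((ZPx_2)x_3)$$
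fixes the first level and has section $E_1(y_2(o_k)x_3)$ at $y$. Conjugating by the diagonal copy of $\mathrm{SL}_4(\mathbb F_p)$ shows that the function $y\mapsto y_2(o_k)$ lies in $\mathcal H$.

By Whitehead's lemma, the elementary group $\mathrm{EL}_4(\mathcal L_k)\le G_k$ contains $\operatorname{diag}(\lambda,\lambda^{-1},1,1)$ for all $\lambda\in\Pi$. Using these elements and $\mathrm{SL}_4(\mathbb F_p)$ in $A_k$, we find that $\mathcal H$ contains all coordinate functions on $X_k$. Hence it contains all functions.

For each $y$, the group $\{g\in G_{k+1}:g@y\in G_k\}$ therefore contains all $E_i(x_j)$. It is normal in $G_{k+1}$, because $G_k$ contains the diagonal copy. So it equals $G_{k+1}$. ∎

### 7.3. Property (T)

We use the following criterion of Ershov and Jaikin-Zapirain [EJ, Theorem 1.2]. Let a group be generated by finite subgroups $H_1,\dots,H_n$, and let $\epsilon<1/(n-1)$. Suppose that, for all $i\ne j$ and every unitary representation of $\langle H_i,H_j\rangle$ without nonzero invariant vectors, any $H_i$-fixed unit vector $\xi$ and $H_j$-fixed unit vector $\xi'$ satisfy $|\langle\xi,\xi'\rangle|\le\epsilon$. Then the group has property (T).

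**Proposition 7.2.** *The group $G_0$ has property (T).*

*Proof.* Let $H_1$ be generated by $E_1(\delta_0)$, $E_1(x_2x_3)$ and the $E_1(Lx_2)$ from (5). Put
$$H_2=\langle E_2(x_3)\rangle,\qquad H_3=\langle E_3(x_4)\rangle,\qquad H_4=\langle E_4(x_1)\rangle.$$
These are finite elementary abelian $p$-groups. The group they generate contains $\mathrm{SL}_4(\mathbb F_p)$. Conjugating by signed permutation matrices then gives all the generators (5).

For each pair $i\ne j$, the commutators between $H_i$ and $H_j$ are central in $\langle H_i,H_j\rangle$. Among $H_2,H_3,H_4$ this is clear. A general element of $H_1$ is $E_1(f)$ with $f=a\delta_0+Lx_2+bx_2x_3$ and $L$ linear. Its commutators with $E_2(cx_3)$, $E_3(cx_4)$ and $E_4(cx_1)$ are
$$E_1(cLx_3+bcx_3^2),\qquad E_1(bcx_2x_4),\qquad E_4(-cf).$$
Each commutes with both subgroups concerned. Thus $\langle H_i,H_j\rangle$ is a finite $p$-group of class at most two.

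It suffices to check the criterion in its nontrivial irreducible representations. If all commutators act trivially, the representation is one-dimensional, and one of the two fixed spaces is zero.

Otherwise, some $[h,h']$ with $h\in H_i$ and $h'\in H_j$ acts by a primitive $p$th root of unity. The vectors $(h')^s\xi$, $0\le s<p$, are then eigenvectors of $h$ with distinct eigenvalues, so they are orthonormal. They all have the same inner product with $\xi'$. Bessel's inequality gives $|\langle\xi,\xi'\rangle|\le1/\sqrt{11}<1/3$. ∎

**Proof of Theorem C.** By Lemma 2.1 and Propositions 7.1 and 7.2, $G_0$ is a just-infinite branch group with property (T). It contains $d(\lambda)=\operatorname{diag}(\lambda,\lambda^{-1},1,1)$ for all $\lambda\in\Pi$, and
$$d(\lambda)\,d(\mu)\,d((\mu\lambda)^{-1})=\operatorname{diag}([\lambda,\mu],1,1,1).$$
Since $\Pi$ acts faithfully on $M_0$, the group $G_0$ contains a copy of $[\Pi,\Pi]$, and hence of $\Lambda$.

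For the last assertion, run the construction with $\Pi=1$ and $|D_n|=1$. All the $G_k$ are then the same group, acting on the regular tree of degree $11^4$. By (7), each generator has only finitely many distinct iterated sections. ∎
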